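\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\BH}{{\mathbb H}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Finsler metrics of scalar flag curvature]{Finsler metrics of scalar flag curvature on closed manifolds and on homogeneous spaces}
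\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify Finsler metrics of scalar flag curvature in dimension $\geq 3$ in two cases, assuming neither reversibility nor a sign of the curvature. On a closed manifold with infinite fundamental group, such a metric differs by a closed 1-form from a hyperbolic Riemannian metric or a locally Minkowski metric. On a simply connected homogeneous space, the only further examples are Randers spheres of constant curvature. In particular, every homogeneous Finsler sphere of constant flag curvature is Randers.
\end{abstract}

\maketitle

\section{Introduction}

All manifolds are connected, and all Finsler metrics are smooth and strongly convex off the zero section. They need not be reversible. A Finsler metric $F$ is of {\em scalar flag curvature} if the curvature of a flag depends only on its flagpole $y$, so that it is a function $K(y)$ on the unit tangent bundle. This is automatic on surfaces. It holds in every dimension for metrics of constant flag curvature, and for locally projectively flat metrics, which are the regular solutions of Hilbert's fourth problem (see \cite{CS}, \cite{Sh}).

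By Schur's lemma, a Riemannian metric of scalar flag curvature in dimension $\geq 3$ has constant curvature. Finsler metrics of scalar flag curvature, on the contrary, depend locally on arbitrary functions. So the analogue of the space form problem is a global question.

\begin{question}\label{closed Q}
Which closed manifolds of dimension $\geq 3$ carry Finsler metrics of scalar flag curvature, and what are these metrics?
\end{question}

Recall that $F$ is {\em Randers} if it is the sum of a Riemannian norm and a 1-form. There are two basic constructions.

\begin{example}\label{ex1}
Let $F_0$ be locally Minkowski, or Riemannian of constant curvature. Let $\beta$ be a closed 1-form such that $F=F_0+\beta$ is positive. Then $F$ and $F_0$ have the same oriented geodesics, hence $F$ is of scalar flag curvature. Its curvature may change sign.
\end{example}

\begin{example}\label{ex2}
Let $W$ be a Killing field with $|W|<1$ on a round sphere. The Randers metric with dual norm $F^*(p)=|p|+p(W)$ has constant positive flag curvature (\cite{BS}, \cite{BRS}). It is homogeneous if $|W|$ is constant.
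\end{example}

The closest earlier results on Question \ref{closed Q} require a sign of the curvature. They are due to Akbar-Zadeh \cite{AZ} and to Mo and Shen \cite{MS}, respectively.

\begin{theorem}\label{old}
Let $(M,F)$ be a closed Finsler manifold.
\begin{enumerate}
\item If the flag curvature is a negative constant, $F$ is Riemannian. If it is zero, $F$ is locally Minkowski.
\item If $\dim M\geq 3$ and $F$ is of scalar flag curvature with $K<0$ everywhere, $F$ is Randers.
\end{enumerate}
\end{theorem}

In addition, \'Alvarez Paiva and Barbosa Gomes \cite{AB} showed that a periodic Finsler metric on $\R^n$ whose geodesics are straight lines is a norm plus a closed 1-form. Our first result needs no hypothesis on the sign of $K$ or on the geodesics.

\begin{theorem}\label{Main1}
Let $(M,F)$ be a closed Finsler manifold of scalar flag curvature and of dimension $n\geq 3$. Then one of the following holds.
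\begin{enumerate}
\item The universal cover of $M$ is homeomorphic to $S^n$.
\item $F=F_0+\beta$, where $F_0$ is locally Minkowski and $\beta$ is a closed 1-form.
\item $F=F_0+\beta$, where $F_0$ is Riemannian of constant negative curvature and $\beta$ is a closed 1-form.
\end{enumerate}
\end{theorem}

This answers Question \ref{closed Q} completely when $\pi_1(M)$ is infinite, and shows that $F$ is then locally projectively flat. We do not classify the metrics in case (1). There, Crofton's formula already gives an infinite-dimensional family of reversible examples, and Bryant \cite{Br} found non-Randers examples of constant curvature. It is natural to ask what remains of this freedom under a transitive group.

\begin{question}\label{hom Q}
What are the homogeneous Finsler manifolds of scalar flag curvature? In particular, is a homogeneous Finsler sphere of constant flag curvature necessarily Randers?
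\end{question}

The second question was studied by M. Xu. He answered it affirmatively for all homogeneous spheres other than ${\rm Sp}(k)/{\rm Sp}(k-1)$ in \cite{Xu1}, and for metrics with $K=1$ having a prime closed geodesic of length $2\pi$ in \cite{Xu2}. Our second result settles both questions in dimension $\geq 3$. (A homogeneous 2-sphere is round.)

\begin{theorem}\label{Main2}
A simply connected homogeneous Finsler manifold of scalar flag curvature and of dimension $\geq 3$ is one of the following.
\begin{enumerate}
\item A sphere as in Example \ref{ex2}, with $|W|$ constant.
\item A Minkowski space.
\item A real hyperbolic space with the metric $F_0+c\,db$, where $F_0$ is the hyperbolic norm, $b$ is a Busemann function and $|c|<1$.
\end{enumerate}
\end{theorem}

Let us compare our method with that of Theorem \ref{old}. Mo and Shen showed that the Matsumoto torsion, whose vanishing characterizes Randers metrics, satisfies the Jacobi equation. When $K<0$, it vanishes by the maximum principle. In our setting it need not vanish, and we use its norm as a change of time. In the absence of conjugate points, this produces a spray on the open set where the torsion is non-zero. Akbar-Zadeh's idea that a bounded tensor cannot grow linearly along geodesics, applied repeatedly, shows that this spray is flat and affine. The resulting flat coordinates are then extended to all points and all directions. The Randers case is treated as a magnetic flow. For homogeneous spheres, we recover all Jacobi fields from the Killing fields.

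\section{Jacobi fields and conjugate points}

Let $(M,F)$ be of scalar flag curvature, forward and backward complete, and of dimension $n\geq 3$. We refer to \cite{CS} and \cite{Sh} for basic Finsler geometry. Write $SM$ for the unit tangent bundle, $\phi_t$ for the geodesic flow and $\gamma_y$ for the geodesic with initial velocity $y$. The fundamental tensor is $g=h+F_y\otimes F_y$, where $h=FF_{yy}$ is the angular metric. It is positive definite on $N_y:=T_xM/\R y\cong {\rm Ker}\,F_y$.

Along a unit speed geodesic $\gamma$, take a parallel orthonormal frame $e_1,\dots,e_{n-1}$ of $N$. The {\em normal Jacobi fields} are the fields $\sum u_ie_i$ whose coefficients all solve
\begin{equation}\label{Hill}
u''+K(\dot\gamma(t))\,u=0 .
\end{equation}
The variation fields of families of unit speed geodesics are exactly the sums of a normal Jacobi field and a constant multiple of $\dot\gamma$. Conjugate points are pairs of zeros of a non-zero solution of \eqref{Hill}. They have maximal multiplicity, so the following argument, known from Riemannian geometry (cf. \cite{Wa}), applies.

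\begin{proposition}\label{sphere}
Suppose that $M$ is simply connected and that some geodesic issuing from $x$ reaches a point conjugate to $x$. Then all unit speed geodesics from $x$ have the same finite first conjugate time, and $M$ is homeomorphic to $S^n$.
\end{proposition}

\begin{proof}
Zeros of solutions of \eqref{Hill} are simple. So the first conjugate time $c(y)$ is finite on an open set $O\subset S_xM$ and smooth there. The map $\psi(y)=\gamma_y(c(y))$ has differential $dc\otimes\dot\gamma_y(c)$. Near a point where $dc\neq0$ it has rank one, so it maps onto a curve and contracts the level sets of $c$. On such a level set, $\phi_c(y)$ is one of the two unit tangent vectors of this curve at a fixed point. Since the level set has dimension $n-2\geq1$, this contradicts the injectivity of $\phi_c$. Thus $c$ and $\psi$ are locally constant. By continuity a component of $O$ is closed, so $O=S_xM$ and $\psi$ has a constant value $x'$.

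The injective continuous map $\phi_c:S_xM\to S_{x'}M$ between spheres is a homeomorphism. Collapse the boundary of the ball $\{F\leq c\}\subset T_xM$ to a point. It follows that $\exp_x$ induces a local homeomorphism $S^n\to M$, which must be a homeomorphism.
\end{proof}

\begin{lemma}\label{bounded}
Suppose that no non-zero solution of an equation $u''+k(t)u=0$ on $\R$ has two zeros. Then a non-zero bounded solution has no zero, and any two bounded solutions are proportional.
\end{lemma}

\begin{proof}
Let $u\not\equiv0$ be bounded with $u(t_0)=0$. Choose a solution $v$ with $uv'-u'v=1$. As $(v/u)'=u^{-2}$ has a positive lower bound, $v/u$ maps each of $(-\infty,t_0)$ and $(t_0,\infty)$ onto $\R$. So $v$ has two zeros, a contradiction. For the second assertion, take a non-trivial linear combination vanishing at a point.
\end{proof}

\section{Matsumoto torsion along geodesics}

In Sections 3--6 we work under the following assumption.

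\begin{assumption}\label{ass}
$(M,F)$ is simply connected, of dimension $n\geq3$, of scalar flag curvature and without conjugate points. Moreover, either
\begin{enumerate}
\item[(a)] it covers a closed Finsler manifold, with deck group $G$; or
\item[(b)] it is homogeneous, and $G$ is the identity component of its isometry group.
\end{enumerate}
\end{assumption}

In both cases $G$ is a Lie group acting properly (\cite{DH}), and $SM/G$ is compact.

\begin{definition}
The {\em Matsumoto torsion} $\bM_y$, $y\in SM$, is the $h$-trace-free part of the Cartan tensor, regarded as a cubic form on $N_y$. Let $m=|\bM|_h$, extended to $TM\setminus0$ as a function of degree $0$. Put $\sU=\{m>0\}\subset TM\setminus0$.
\end{definition}

We use two known facts. First, $\bM$ is, up to a factor, the Pick cubic form of the indicatrix. So a connected open piece of the indicatrix on which $\bM=0$ lies on a quadric (the Pick--Berwald theorem, \cite[Chapter II]{NS}). In particular, $\sU$ is empty exactly when $F$ is Randers. Second, the components of $\bM$ in a parallel frame along a geodesic solve \eqref{Hill} (\cite{MS}). They are bounded, so Lemma \ref{bounded} gives the following.

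\begin{proposition}\label{m}
The set $\sU$ is invariant under the geodesic flow. Along each unit speed geodesic in $\sU$, the function $m$ is a bounded positive solution of \eqref{Hill}.
\end{proposition}

In case (b) the group $G$ may fail to be unimodular, so the next statement is not just a consequence of recurrence.

\begin{proposition}\label{return}
For a dense set of $y\in\sU\cap SM$, we have $\limsup_{|t|\to\infty}m(\phi_ty)>0$.
\end{proposition}

\begin{proof}
In case (a), apply Poincar\'e recurrence to the Liouville measure of the closed quotient.

In case (b), fix $o\in M$. The Liouville measure is the image of $dg\otimes\nu$ under $G\times S_oM\to SM$, where $dg$ is a left Haar measure and $\nu$ is a smooth positive measure on $S_oM$. Choose a smooth compactly supported function $\rho\geq0$ on $M$ with $\int_G\rho(go)\,dg=1$, and define $\chi$ by $e^{\chi(x)}=\int_G\rho(gx)\,dg$. Each element of $G$ changes $\chi$ by an additive constant. Hence $d\chi$ is $G$-invariant, and $d\chi(\xi)$ is constant for each Killing field $\xi\in\fg$. Let $f\geq0$ be a measurable $G$-invariant function on $SM$. Integrating $\rho\cdot(f\circ\phi_t)$ over $SM$ and using the invariance of the Liouville measure, we get
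\begin{equation}\label{transport}
\int_{S_oM}f(\phi_ty)\,d\nu=\int_{S_oM}f(y)\,e^{\chi(\gamma_y(-t))}\,d\nu .
\end{equation}

Let $Z$ be the set of $y\in\sU\cap SM$ with $m(\phi_ty)\to0$ as $t\to\pm\infty$. We claim that
\begin{equation}\label{diverge}
\int_\R e^{\chi(\gamma_y(t))}\,dt=\infty\quad\mbox{for every } y\in Z.
\end{equation}
Put $s=\int_0^tm^{-2}dt$ along $\gamma=\gamma_y$. Then $m$ and $ms$ form a basis of solutions of \eqref{Hill}, and $s/t\to\infty$ as $|t|\to\infty$. Each $\xi\in\fg$ restricts to
$$\ell(\xi)\,\dot\gamma+m\sum\big(a_i(\xi)+s\,b_i(\xi)\big)e_i$$
for some linear forms $\ell,a_i,b_i$ on $\fg$. By transitivity, the linear system $\ell(\xi)=1$, $a_i(\xi)+sb_i(\xi)=0$ has rank $n$. So it has a solution $\xi(s)$ rational in $s$. Thus $d\chi(\dot\gamma)=d\chi(\xi(s))$ is a rational function of $s$. It is bounded, so it equals $c+O(1/|s|)$ with the same constant $c$ at both ends. Therefore $\chi(\gamma(t))=ct+o(\log|t|)$, which proves \eqref{diverge}.

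For $y\in Z$, let $I(y)$ be the set of $t$ for which $m(\phi_ty)$ exceeds half its supremum. It has finite positive measure $|I(y)|$. Put $f(y)=1/|I(y)|$ if $y\in Z$ and $0\in I(y)$, and $f(y)=0$ otherwise. Then $\int_\R f(\phi_ty)\,dt$ is the indicator function of $Z$. Integrate \eqref{transport} over $t$. The left side becomes $\nu(Z\cap S_oM)<\infty$. By \eqref{diverge}, the right side becomes $0$ or $\infty$. So $\nu(Z\cap S_oM)=0$.
\end{proof}

\section{The spray determined by the Matsumoto torsion}

\begin{definition}
Put $\Phi=F/m^2$ on $\sU$. Let $\sG^i$ be the coefficients of the geodesic spray $X$ of $F$. Define a spray on $\sU$ by
$$\widetilde\sG^i=\sG^i+Py^i,\qquad P=-(Xm)/m.$$
Its geodesics are those of $F$, parametrized so that $\Phi$ is constant.
\end{definition}

For a tensor $T=T(x,y)$ on $\sU$, write $T_{\cdot k}=\partial T/\partial y^k$. Write $T_{|k}$ for the horizontal derivative with respect to the Berwald connection $\Gamma^a_{ij}=\widetilde\sG^a_{\cdot i\cdot j}$, and put $T'=T_{|k}y^k$. Let $B^a_{ijk}=\Gamma^a_{ij\cdot k}$ and let $R^a_k$ be the Riemann curvature of $\widetilde\sG$. We recall some identities valid for any spray (\cite{Sh}). We have $y^a_{|k}=0$, $B^a_{ijk}y^k=0$, and
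\begin{equation}\label{B}
T_{i|k\cdot l}=T_{i\cdot l|k}-B^a_{ikl}T_a,
\end{equation}
with one such $B$-term for each index of a covariant tensor. Contraction with $y^k$ gives
\begin{equation}\label{V}
(T_{\cdot l})'=(T')_{\cdot l}-T_{|l}.
\end{equation}
If $R^a_k=0$, then horizontal derivatives commute, and so
\begin{equation}\label{H}
(T_{|l})'=(T')_{|l}.
\end{equation}
The Euler--Lagrange equation of $F$ reads $(F_{\cdot i})'=F_{|i}$. By \eqref{V}, the symmetric tensor $(F_{\cdot i\cdot j})'$ equals the skew tensor $F_{\cdot j|i}-F_{\cdot i|j}$. Hence
\begin{equation}\label{Fyy}
(F_{yy})'=0 .
\end{equation}
This holds for any spray with the oriented geodesics of $F$. In our case also $\Phi'=0$. Thus $H:=\Phi F_{yy}=h/m^2$ is a metric on $N$ with $H'=0$.

\begin{definition}
A covariant tensor on $\sU$ is {\em natural} if it is smooth, $G$-invariant and positively homogeneous in $y$. It is {\em normal} if its contraction with $y$ in any index vanishes. A {\em first integral} is a natural function $\psi$ of degree $0$ with $\psi'=0$.
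\end{definition}

\begin{lemma}\label{growth}
Let $T$ be natural and normal. If some iterated derivative $T'',T''',\dots$ vanishes identically, then $T'=0$.
\end{lemma}

\begin{proof}
Consider a geodesic of $\widetilde\sG$ with $\Phi=1$. Its parameter $s=\int m^{-2}dt$ runs over $\R$, because $m$ is bounded. In a parallel $H$-orthonormal frame of $N$, the components of $T$ are polynomials in $s$. They are bounded on each set $\{\Phi=1,\ m\geq\varepsilon\}$, since this set is compact modulo $G$. So they are constant along the dense set of geodesics given by Proposition \ref{return}.
\end{proof}

Put $\ell_k=\Phi_{\cdot k}/\Phi$ and $\lambda_k=\Phi_{|k}/\Phi$. Then $\lambda$ is normal, $\ell_ky^k=1$, and $\ell'=-\lambda$ by \eqref{V}.

\begin{proposition}\label{R=0}
We have $R^a_k=0$ and $\lambda'=0$.
\end{proposition}

\begin{proof}
The projective change by $P$ adds $(P^2-XP)\delta^a_k$ to the Riemann curvature, modulo multiples of $y^a$ (\cite{Sh}). By Proposition \ref{m}, $P^2-XP=(X^2m)/m=-KF^2$. So $R^a_k=\tau_ky^a$ for a normal covector $\tau$.

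The tensor $R^a_{kl}=\frac13(R^a_{k\cdot l}-R^a_{l\cdot k})$ satisfies $R^a_{kl}y^l=R^a_k$ and the Bianchi identity $R^a_{kl|j}+R^a_{lj|k}+R^a_{jk|l}=0$. Contracting the latter with $y^j$, we find that $\tau'_k\delta^a_l-\tau'_l\delta^a_k$ is a multiple of $y^a$. Since $N$ has rank $\geq2$, this gives $\tau'=0$. The Ricci identity says that $\Phi_{|k|l}-\Phi_{|l|k}$ equals $R^a_{kl}\Phi_{\cdot a}$ up to sign. Contracting it with $y^l$ gives $\lambda'=\pm\tau$. Thus $\lambda''=0$, and Lemma \ref{growth} yields $\tau=0$.
\end{proof}

From now on we may use \eqref{H}.

\begin{lemma}\label{integral}
If $\psi$ is a first integral, then $\psi_{\cdot k}=0$ wherever $\lambda\neq0$.
\end{lemma}

\begin{proof}
The normal covector $\psi_{\cdot k}$ has $(\psi_{\cdot k})'=-\psi_{|k}$ and $(\psi_{\cdot k})''=0$. So $\psi_{|k}=0$ by Lemma \ref{growth}, and then $(\psi_{\cdot k\cdot l})'=-\psi_{|l\cdot k}=0$. The tensor $T_{kl}=\psi_{\cdot k\cdot l}+\ell_k\psi_{\cdot l}+\ell_l\psi_{\cdot k}$ is normal. It satisfies $T'_{kl}=-\lambda_k\psi_{\cdot l}-\lambda_l\psi_{\cdot k}$ and $T''=0$. Apply Lemma \ref{growth} again.
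\end{proof}

\begin{proposition}\label{lambda}
We have $\lambda=0$.
\end{proposition}

\begin{proof}
Put $\omega_{kl}=\Phi_{|k\cdot l}$. By \eqref{V} and \eqref{H},
$$(\Phi_{\cdot k\cdot l})'=-\omega_{kl}-\omega_{lk},\qquad \omega_{kl}'=-\Phi_{|k|l},\qquad\omega''=0.$$
Since $\Phi_{yy}$ is normal, Lemma \ref{growth} shows that $(\Phi_{yy})'=0$, i.e., $\omega$ is skew. Then $\omega'=0$, being both skew and symmetric. Also $\omega_{kl\cdot j}=0$, being skew in $k,l$ and symmetric in $l,j$. So $\omega$ is locally constant on each fiber of $\sU$, and $\Phi\lambda_k=\omega_{kl}y^l$.

Suppose that $\lambda\neq0$ at some point of a component $C$ of $\sU\cap T_xM$. By Lemma \ref{integral}, the first integral $|\lambda|^2_H$ is a positive constant on $C$. At a unit vector $y$, it equals $m^6|\omega(\cdot,y)|_h^2$. Hence $m$ has a positive lower bound on $C$. It follows that $C=T_xM\setminus0$, that $\omega$ is non-degenerate on $T_xM$, and that all first integrals are constant on $C$.

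Let $\tilde g=H+\Phi_y\otimes\Phi_y$. In a frame $(y,v_1,\dots,v_{n-1})$, its determinant is $\Phi^2\det H(v_i,v_j)$. So $\det\omega/\det\tilde g$ is a first integral. The coefficients of the characteristic polynomial of $\Phi_{yy}$ relative to $F_{yy}$ on $N$ are first integrals as well. Thus $\det\tilde g$, computed in a fixed basis of $T_xM$, and these relative eigenvalues are constant on $C$. The eigenvalues are positive, because $\Phi_{yy}$ is positive definite on $N$ at a minimum point of $\Phi$ on a Euclidean sphere.

So $\Phi$ is a Minkowski norm on $T_xM$ whose fundamental tensor $\Phi\Phi_{yy}+\Phi_y\otimes\Phi_y$ has constant determinant. By Deicke's theorem \cite{De}, such a norm is Euclidean. On its unit sphere, $\Delta F+(n-1)F$ is the trace of $F_{yy}$ relative to $\Phi_{yy}$, hence constant. Therefore $F|_{T_xM}$ is a multiple of $\Phi$ plus a linear form. Then $\bM=0$ on $S_xM$, a contradiction.
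\end{proof}

\begin{proposition}\label{affine}
On $\sU$ we have $B=0$, and the horizontal derivatives of $\Phi$, $F_{yy}$ and $\tilde g=H+\Phi_y\otimes\Phi_y$ vanish.
\end{proposition}

\begin{proof}
By Proposition \ref{lambda}, the positive definite tensor $\tilde g$ satisfies $\tilde g'=0$. Using it in place of $H$, we see that Lemma \ref{growth} holds for all natural tensors, normal or not. Hence, by \eqref{V} and \eqref{H}, a natural tensor $T$ with $T'=0$ satisfies $T_{|k}=0$ and $(T_{\cdot k})'=0$. This applies to $\Phi$, $F_{yy}$, $\tilde g$, and then to $\tilde g_{ij\cdot l}$. Now \eqref{B} gives $\tilde g_{aj}B^a_{ikl}+\tilde g_{ai}B^a_{jkl}=0$. So $\tilde g_{aj}B^a_{ikl}$ is skew in $i,j$ and symmetric in $i,k$, and must vanish.
\end{proof}

\section{Flat coordinates}

\begin{proposition}\label{develop}
Suppose that $\sU\neq\emptyset$. Then $M$ can be identified with $\R^n$ so that $F$ is uniformly comparable to the Euclidean norm, and so that $\R^n\times C\subset\sU$ and $\widetilde\sG^i=0$ on $\R^n\times C$ for some non-empty open cone $C$.
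\end{proposition}

\begin{proof}
Choose a closed ball $D\subset\sU\cap T_{x_0}M$ with center $y_0$. Along a path from $x_0$, lift all points of $D$ horizontally, for as long as these lifts exist in $\sU$. The image of $D$ is connected and $B=0$, so $\Gamma$ is constant on it. Thus all the lifts solve the same linear differential equation, and are given by linear isomorphisms $P_t$. Put $f_t=F\circ P_t$. By Proposition \ref{affine}, $\Phi\circ P_t=\Phi$ and $(f_t)_{yy}=(f_0)_{yy}$ on $D$.

We claim that $f_t$ has a positive lower bound on $D$, independent of $t$ and of the path. The fundamental tensor of a Minkowski norm $f$ has determinant
$$f^{n+1}\,|y|^{-2}\det(f_{yy}|_{y^\perp})$$
in any Euclidean structure. The ratio of the values of $\det g$ at two points of one tangent space is bounded, since $SM/G$ is compact. Hence $\max_Df_t/\min_Df_t$ is uniformly bounded. Choose $v\notin\R y_0$ with $y_0\pm v\in D$. The number $f_t(y_0+v)+f_t(y_0-v)-2f_t(y_0)$ is positive and independent of $t$, so $\max_Df_t$ has a positive lower bound. This proves the claim.

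Therefore $m^2=F/\Phi$ has a uniform positive lower bound on $P_tD$. So the lifts exist along the whole path, and stay in a subset of $\sU$ which is compact modulo $G$. The horizontal distribution is integrable by Proposition \ref{R=0}. Its leaf through $y_0$ has the path lifting property, so it is a section over the simply connected manifold $M$. Along this section, $\Gamma$ is a flat torsion-free connection on $M$, and $\tilde g$ is a parallel Riemannian metric. This metric is uniformly comparable to $F$, hence complete, hence Euclidean. Take for $C$ the cone over the interior of $D$.
\end{proof}

\begin{proposition}\label{Minkowski}
Suppose that $\sU\neq\emptyset$. In the above coordinates, $F(x,y)=F_0(y)+\beta_x(y)$, where $F_0$ is a Minkowski norm and $\beta$ is a closed $G$-invariant 1-form.
\end{proposition}

\begin{proof}
Put $\sD^{ij}=\sG^iy^j-\sG^jy^i$. We first show that $\sD=0$, i.e., that all geodesics are straight. Since $\sD$ is unchanged when $\sG$ is replaced by $\widetilde\sG$, it vanishes on $\R^n\times C$. So it suffices to show that its fourth derivative $\partial_y^4\sD$ vanishes everywhere. This holds on $\sU$ because $B=0$, hence to infinite order on the closure $\overline\sU\subset TM\setminus0$.

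Let $V$ be a component of $(T_xM\setminus0)\setminus\overline\sU$. Near each point of $V$ in $TM$ we have $\bM=0$. So $F$ satisfies there an equation $Q_{x'}(y,F(x',y))=0$, where $Q_{x'}$ is a non-degenerate quadratic form in $n+1$ variables, unique up to scale and smooth in $x'$. By uniqueness and the connectedness of $V$, the 1-jet at $x$ of $x'\mapsto[Q_{x'}]$ is the same for all points of $V$. Fix a family $Q$ with this 1-jet. As $\sG(x,\cdot)$ involves only the 1-jet of $F$ in $x$, we can compute $\sD$ on $V$ from this one family. In particular it is analytic on $V$.

Since $T_xM$ meets $\sU$, the set $V$ has a boundary point $y_1\in\overline\sU$. By continuity, $\partial_yQ+(\partial_FQ)F_y=0$ at $y_1$. So $\partial_FQ\neq0$ there, because $Q_x$ is non-degenerate. The implicit function theorem now extends $\sD|_V$ analytically to a neighborhood of $y_1$. The Taylor series of the extension at $y_1$ is that of $\sD$, so its fourth derivative vanishes near $y_1$. Hence $\partial_y^4\sD=0$ on $V$, as required.

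Now \eqref{Fyy}, applied to the spray of straight lines, gives $F_{yy}(x+sy,y)=F_{yy}(x,y)$. Differentiating in $x$ and in $y$, we get
$$F_{yyy}(x+sy,y)=F_{yyy}(x,y)-sF_{yyx}(x,y).$$
The left side is bounded in $s$, since $SM/G$ is compact and $F$ is comparable to the Euclidean norm. So $F_{yyx}=0$, and the norms $F(x,\cdot)$ differ from each other by linear forms. Let $\beta_x$ be the centroid of the dual unit ball at $x$. Then $\beta$ is $G$-invariant, and $F-\beta$ is a Minkowski norm $F_0$ independent of $x$. The Euler--Lagrange equation along straight lines gives $d\beta=0$.
\end{proof}

\section{Randers metrics without conjugate points}

In this section $F=\alpha+\beta$ is Randers. Both $\alpha$ and $\beta$ are $G$-invariant, and $\sup|\beta|<1$. Lengths, the connection $\nabla$ and the curvatures $R$ and $\sec$ refer to $\alpha$. Parametrized by $\alpha$-length, the geodesics of $F$ solve the magnetic equation $\nabla_vv=Yv$, where $v$ is the velocity and $Y$ is the skew endomorphism corresponding to $d\beta$, with the appropriate sign. Here a prime denotes the derivative along such a curve.

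Let $D$ be the connection and $Y^\perp$ the skew endomorphism induced on $v^\perp$. A variation field $J$ through unit speed solutions satisfies $J''+R(J,v)v=(\nabla_JY)v+YJ'$ and $\la J',v\ra=0$. For its component $w$ in $v^\perp$, this gives
$$D^2w-Y^\perp Dw+R(w,v)v-(\nabla_wY)v+\la w,Yv\ra Yv=0.$$
In terms of the metric connection $\widetilde D=D-\frac12Y^\perp$, it reads $\widetilde D^2w+\sR w=0$. For a unit vector $w\perp v$,
$$\la\sR w,w\ra=\sec(v,w)+\tfrac34\la Yv,w\ra^2+\tfrac14|Yw|^2+\la(\nabla_wY)w,v\ra .$$
This is the magnetic curvature of \cite{As}.

\begin{lemma}\label{magnetic}
We have $\sR=k(v)\,{\rm Id}$ for a function $k$, and Lemma \ref{bounded} applies to $u''+ku=0$. Moreover, for orthonormal $v,w$,
\begin{equation}\label{even}
\sec(v,w)+\tfrac34\la Yv,w\ra^2+\tfrac14|Yw|^2=\tfrac12\big(k(v)+k(-v)\big),
\end{equation}
and there is a vector field $\zeta$ such that, for all $a,b$,
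\begin{equation}\label{odd}
(\nabla_aY)b=\la a,b\ra\zeta-\la\zeta,b\ra a.
\end{equation}
\end{lemma}

\begin{proof}
Identify $v^\perp$ with $N$. The solutions $w$ are the normal Jacobi fields of Section 2. In the new parameter, their coefficients still solve a single scalar equation. After rescaling the frame $e_i$ by a positive function, this equation has the form $u''+ku=0$. Two monic second order systems with the same solutions coincide. Comparing terms of order one and zero, we see that the rescaled frame is $\widetilde D$-parallel and that $\sR=k\,{\rm Id}$. Zeros of solutions are unaffected by these changes.

The part of $\la\sR w,w\ra=k(v)$ which is even in $v$ is \eqref{even}. The odd part says that $\la(\nabla_wY)w,v\ra$ is independent of the unit vector $w\perp v$. Summing over a basis of $v^\perp$ shows that it equals $\la\zeta,v\ra$ with $(n-1)\zeta={\rm div}\,Y$. So \eqref{odd} holds for $a=b$. The difference of its two sides is therefore a 3-form. Its cyclic sum vanishes since $d\beta$ is closed, so it is zero.
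\end{proof}

\begin{proposition}\label{Randers}
The form $\beta$ is closed, and $\alpha$ has constant curvature $\leq0$.
\end{proposition}

\begin{proof}
Let $|Y|$ be the Hilbert--Schmidt norm. From \eqref{odd},
\begin{equation}\label{norms}
\nabla_a|Y|^2=4\la Ya,\zeta\ra,\qquad (Yv)'=\zeta-\la\zeta,v\ra v+Y^2v.
\end{equation}
Hence $\psi=\frac12|Y|^2-|Yv|^2$ is constant along geodesics. Its derivative along a variation has the form $\la p,\widetilde Dw\ra-\la q,w\ra$, where $p=2(Y^2v)^\perp$ is the vertical gradient. This expression is constant for every solution $w$. It follows that $q=\widetilde Dp$ and $\widetilde D^2p+kp=0$. As $p$ is bounded, Lemma \ref{bounded} gives $p=up_0$, where $p_0$ is $\widetilde D$-parallel and $u$ is a solution which is nowhere zero or identically zero.

If $v$ is an eigenvector of $Y^2$, then $p$ vanishes at $v$, hence along its geodesic. So $d\psi=0$ at $v$. Summing the horizontal derivatives of $\psi$ over an orthonormal eigenbasis gives $(\frac n2-1)\nabla|Y|^2=0$. Thus $|Y|$ is constant and $Y\zeta=0$. By \eqref{odd} and \eqref{norms}, $|Yv|$ is now constant along geodesics, and
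$$(Y^2v)'=-\la\zeta,v\ra Yv+Y^3v$$
is orthogonal to $Y^2v$. So $|p|^2=4(|Y^2v|^2-|Yv|^4)$ is constant along geodesics. Therefore $k(v)=0$ whenever $p\neq0$.

If $Y^2$ were not scalar at some point, $k$ would vanish on the whole unit sphere there. Exchanging $v$ and $w$ in \eqref{even} would give $|Yv|=|Yw|$ for all orthonormal pairs, a contradiction. Hence $Y^2=-c^2\,{\rm Id}$ for a constant $c\geq0$. The same exchange now shows that the right side of \eqref{even} depends only on the base point.

Suppose that $c>0$. Then $\zeta=0$, so $I=Y/c$ is a K\"ahler structure and $n\geq4$. By \eqref{even}, the holomorphic sectional curvature is a function $\sigma$ of the base point, so that $\sec(v,w)=\frac\sigma4(1+3\la Iv,w\ra^2)$. Comparison with \eqref{even} gives $\sigma=-c^2$. Thus $M$ is a complex hyperbolic space. For a disc in a complex geodesic, Stokes' theorem gives $c\cdot{\rm area}\leq\sup|\beta|\cdot{\rm perimeter}$. The ratio of perimeter to area tends to $c$ for large discs, contradicting $\sup|\beta|<1$.

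So $Y=0$. By \eqref{even} and Schur's lemma, $\alpha$ has constant curvature. It is not positive, since there are no conjugate points.
\end{proof}

\section{Invariant metrics on spheres}

We now drop Assumption \ref{ass}. In this section $F$ is a homogeneous metric of scalar flag curvature on a sphere, and has conjugate points. By Proposition \ref{sphere}, all unit speed geodesics have the same first conjugate time $T$. Call $F$ {\em standard} if it is as in Example \ref{ex2}, with $|W|$ constant. The symbol $\delta$ denotes the derivative along a family of unit speed geodesics.

\begin{proposition}\label{S3}
If $F$ is left-invariant on ${\rm SU}(2)$, then its indicatrix in the Lie algebra is a round sphere. In particular, $F$ is standard.
\end{proposition}

\begin{proof}
Identify the Lie algebra with $(\R^3,\times)$, and let $S\subset\R^3$ be the indicatrix. We trivialize the tangent bundle by right translations, so that the Killing fields of the left action are the constant vectors. For a family of geodesics, put $\Omega=\dot\gamma\gamma^{-1}$ and $j=(\delta\gamma)\gamma^{-1}$. Then
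\begin{equation}\label{zero}
\delta\Omega=\partial_tj+j\times\Omega .
\end{equation}
(Such a compatibility equation also underlies Hitchin's study \cite{Hi} of ${\rm SU}(2)$-invariant twistor spaces.)

\medskip\noindent{\em Step 1. Jacobi fields.}
Fix $y\in S$, and let $\Pi$ be the plane through $0$ parallel to $T_yS$. Since the momentum is conserved, normal Jacobi fields along $\gamma_y$ take values in $\Pi$. They form the space
$$\sJ=\{E(t)(u_1a+u_2b):a,b\in\Pi\},$$
where $E(t)\in{\rm GL}(\Pi)$ is the parallel transport and $u_1,u_2$ solve \eqref{Hill} with initial data $(1,0)$ and $(0,1)$. The constants belong to $\sJ$, so $E^{-1}=u_1+u_2A$ for some $A\in{\rm End}(\Pi)$. Every solution of \eqref{Hill} has a zero by Sturm's theorem, so $A$ has no real eigenvalue. Write $A=p+qI$ with $p\in\R$, $q<0$ and $I^2=-1$. Put $u=u_1+(p+iq)u_2$, and define $s(t)$ by $e^{is}=\bar u/u$ and $s(0)=0$. Then
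$$\sJ=\{a+e^{sI}b:a,b\in\Pi\},\qquad\kappa:=\dot s=-2q/|u|^2>0,\qquad s(T)=2\pi.$$
The velocity $\Omega$ differs from a constant by an element of $\sJ$. So $\Omega=\omega(s)$, where
$$\omega(s)=\xi+e^{sI}b=\xi+{\rm Re}(ze^{is}),\qquad z=b-i\,Ib,$$
for some $\xi\in\R^3$ and $b\in\Pi$. All these data depend smoothly on $y$.

If $b=0$, then $\gamma_y(t)=e^{ty}$. In this case the rotation ${\rm Ad}(e^{ty})$ preserves $\Pi$, and carries the angular metric at time $0$ to the one at time $t$. So $|u|^2=\det E^{-1}=1$ and $\kappa$ is constant. Also $y\perp\Pi$.

\medskip\noindent{\em Step 2. $\kappa$ is constant.}
Regard $\kappa$ as a function of $s$, and let $\bar\kappa(y)$ be its mean over $[0,2\pi]$. Since $\int_0^{2\pi}ds/\kappa=T$, we have $\bar\kappa\geq2\pi/T$, with equality exactly when $\kappa$ is constant on $[0,2\pi]$.

Suppose that $b\neq0$, and take a family of geodesics with $j=\omega_s$. Its members are left translates of geodesics $\gamma_{y(\epsilon)}$, for a curve $y(\epsilon)$ in $S$. Let $f=\delta s$ at fixed $t$, and take $\delta\omega$ and $\delta\kappa$ at fixed $s$. Then \eqref{zero} and $\dot s=\kappa$ give
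\begin{equation}\label{variation}
\delta\omega+f\omega_s=\kappa\omega_{ss}+\omega_s\times\xi+Ib\times b,\qquad\delta\kappa=\kappa f_s-\kappa_sf.
\end{equation}
By the first equation, ${\rm Re}((\kappa+if)ze^{is})$ is a trigonometric polynomial of degree $\leq1$. As $z$ and $\bar z$ are independent,
$$\kappa+if=c_0+c_1e^{-is}+c_2e^{-2is}.$$
Taking the mean of the second equation, we get $\delta\bar\kappa=-|c_1|^2-2|c_2|^2$. So $\kappa$ is constant at a maximum point of $\bar\kappa$ on $S$, whether or not $b=0$ there. Hence $\bar\kappa\equiv2\pi/T$, and $\kappa\equiv2\pi/T$.

\medskip\noindent{\em Step 3. The indicatrix.}
Now $f=0$, and \eqref{variation} becomes $\delta\xi=Ib\times b$ and $\delta z=-\kappa z+iz\times\xi$. For the complex bilinear scalar product, this gives
$$\delta(z\cdot z)=-2\kappa\,z\cdot z,\qquad\delta(z\cdot\xi)=-\kappa\,z\cdot\xi .$$
These two products are unchanged by left translations, and vanish where $b=0$. Considering the maxima of their absolute values on $S$, we see that they vanish identically.

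Thus on $S'=\{b\neq0\}\subset S$ we have $\xi\perp\Pi$ and $I=\nu\times(\cdot)$, for a smooth unit normal $\nu$ of $S$. Therefore
$$\gamma_y(t)=e^{\kappa t\nu}e^{tw},\qquad w=y-\kappa\nu .$$
A variation of $y$ produces the normal Jacobi field
$$\int_0^se^{rI}\delta\nu\,dr+{\rm Ad}(e^{s\nu})\int_0^t{\rm Ad}(e^{rw})\delta w\,dr.$$
The first term lies in $\sJ$, so the second does too. It follows that ${\rm Ad}(e^{tw})\delta w=e^{-sI}a$ for some $a\in\Pi$. The left side has constant scalar product with $w$. So $\delta w\neq0$ would imply $w\perp\Pi$, hence $y=\xi+b\perp\Pi$, contrary to $b\neq0$.

So $w$ is a non-zero constant on each component of $S'$, and this component lies on the sphere $|y-w|=\kappa$. Its boundary points satisfy $y\perp\Pi$, which holds at only two points of this sphere. Hence $S$ is this sphere. If $S'$ is empty, then $y\perp\Pi$ everywhere and $S$ is a sphere centered at $0$.
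\end{proof}

\begin{proposition}\label{S7}
If $F$ is ${\rm Sp}(2)$-invariant on $S^7\subset\BH^2$, then $F^*(x,p)=c|p|+\la p,xw\ra$ for some $c>0$ and $w\in{\rm Im}\,\BH$.
\end{proposition}

\begin{proof}
Identify covectors with vectors by the round metric. The orbits of ${\rm Sp}(2)$ on $T^*S^7$ are the level sets of $\rho=|p|$ and $\mu=x^*p\in{\rm Im}\,\BH$. We work on the connected dense open set $|\mu|<\rho$, where $x$ and $p$ form an $\BH$-basis. There $F^*=f(\rho,\mu)$ with $f$ smooth. We have $f_\rho>0$, because $(F^*)^2$ is a strongly convex radial function of $p-x\mu$. The Hamiltonians $\rho$ and $\mu$ generate the round geodesic flow and right multiplication by ${\rm Sp}(1)$, and these commute. So a geodesic of $F$ has the form
$$\gamma(t)=\gamma_0(s(t))\,k(t),\qquad\dot s=f_\rho,\quad k^{-1}\dot k=f_\mu,\quad s(0)=0,\quad k(0)=1,$$
where $\gamma_0$ is a unit speed great circle. Regard a field along $\gamma$ as a field along $\gamma_0$ by multiplying it by $k^{-1}$. Let $\sJ$ and $\sJ_0$ be the spaces of normal Jacobi fields of $F$ and of the round metric. We claim that $\sJ=\sJ_0$.

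The momentum $\ell(\xi)=\la p,\xi x\ra$, $\xi\in\mathfrak{sp}(2)$, is conserved by both flows. For $\xi$ in the 9-dimensional space ${\rm Ker}\,\ell$, the field $\xi\gamma_0$ lies in $\sJ\cap\sJ_0$. Using the basis dual to $\gamma_0(0),\gamma_0'(0)$, we find an $\BH$-basis $\nu_1,\nu_2$ such that $\nu=\nu_1\cos s+\nu_2\sin s$ is $\BH$-orthogonal to $\gamma_0(s)$. The isotropy algebra at $\gamma(t)$ is $\fh_t=\{\nu q\nu^*:q\in{\rm Im}\,\BH\}$. These subspaces span a copy of ${\rm Sym}^2\R^2\otimes{\rm Im}\,\BH$, which must be ${\rm Ker}\,\ell$, and
$$\fh_t=(1,z_0,z_0^2)\otimes{\rm Im}\,\BH,\qquad z_0=\tan s.$$
So $1$, $z_0$ and $z_0^6$ occur among the Pl\"ucker coordinates of $\fh_t$. On the other hand, let $z$ be a ratio of two independent solutions of \eqref{Hill}. Then $\fh_t$ is the kernel of the surjective evaluation map ${\rm Ker}\,\ell\to N$, which is given, up to a scalar, by a $6\times9$ matrix linear in $z$. So its Pl\"ucker coordinates are proportional to polynomials of degree $\leq6$ in $z$. It follows that $z_0$ is a M\"obius function of $z$.

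An element of $\fh_{t_0}$ gives a field $u_0e\in\sJ$, where $u_0(t_0)=0$ and $e$ is parallel. As $t_0$ varies, these $e$ span $N$, because the $\fh_{t_0}$ span ${\rm Ker}\,\ell$. Hence $\sJ$ is spanned by the fields $r\cdot\xi\gamma_0$, where $\xi\in\fh_{t_0}$ and $r$ is a rational function of $z$ of degree $\leq1$ with no pole other than $z(t_0)$. The same description holds for $\sJ_0$, with $z_0$ in place of $z$. This proves the claim.

If $\ell(\xi)=1$, then $\xi\gamma-\dot\gamma\in\sJ$ and $\xi\gamma_0\in\sJ_0+\R\gamma_0'$. So every variation field of $\gamma$, including $\dot\gamma$, lies in $\sJ_0+\R\gamma_0'$. We have
$$(\delta\gamma)k^{-1}=\delta\gamma_0+(\delta s)\gamma_0'+\gamma_0\,a,\qquad a=(\delta k)k^{-1}\in{\rm Im}\,\BH.$$
Thus $\gamma_0a$ is a round Jacobi field plus a field tangent to $\gamma_0$. With primes denoting $d/ds$, it follows that
$$(\gamma_0a)''+\gamma_0a=2\gamma_0'a'+\gamma_0a''$$
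lies in the real span of $\gamma_0$ and $\gamma_0'$. These vectors form an $\BH$-basis, so $a'$ is real, hence zero.

For the variation by time shifts, this says that $\dot kk^{-1}$ is constant. So $k=e^{tw}$, where $w$ is the initial value of $f_\mu$. For an arbitrary variation of the initial covector we have $a(0)=0$, so $a\equiv0$ and $\delta w=0$. Thus $f_\mu$ is constant, and the formula follows by homogeneity.
\end{proof}

\begin{proposition}\label{standard}
In every dimension $n\geq3$, the metric $F$ is standard.
\end{proposition}

\begin{proof}
By the classification of Montgomery, Samelson and Borel (see \cite{On}), an effective transitive action of a compact connected Lie group on a sphere is equivalent to a linear action of one of
$${\rm SO}(n+1),\ G_2,\ {\rm Spin}(7),\ {\rm Spin}(9),\ {\rm SU}(k),\ {\rm U}(k),$$
$${\rm Sp}(k),\ {\rm Sp}(k){\rm U}(1),\ {\rm Sp}(k){\rm Sp}(1).$$
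In the first three cases, the isotropy group is transitive on directions and $F$ is round. It remains to treat ${\rm Sp}(k)$ for $k\geq1$, ${\rm SU}(k)$ for $k\geq3$, and ${\rm Spin}(9)$.

The fixed sphere of a compact group of isometries is totally geodesic. So the induced metric is of scalar flag curvature, with the same equations \eqref{Hill}. By averaging, its dual norm is the restriction of $F^*$ to the fixed covectors.

For ${\rm Sp}(1)$, use Proposition \ref{S3}. For ${\rm Sp}(k)$ with $k\geq2$, every covector is equivalent to one fixed by $\sigma={\rm diag}(1,1,-1,\dots,-1)$. So the formula of Proposition \ref{S7} holds on the whole sphere.

For $k\geq3$, the groups ${\rm SU}(k)$ and ${\rm U}(k)$ have the same orbits on covectors, and each orbit meets the fixed set of $\sigma$. On the fixed 3-sphere, $F^*=c|p|+p(W)$ by Proposition \ref{S3}. The field $W$ is ${\rm U}(2)$-invariant, hence a multiple of $ix$. So this formula too holds everywhere.

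For ${\rm Spin}(9)$, the isotropy group ${\rm Spin}(7)$ acts transitively on $S^6\times S^7\subset\R^7\oplus\R^8$, with stabilizer ${\rm SU}(3)$. Thus $F$ is reversible, and every covector is equivalent to one fixed by ${\rm SU}(3)$. The fixed set of ${\rm SU}(3)$ is a great 3-sphere. The centralizer acts on it transitively, through a subgroup of ${\rm O}(4)$ which therefore contains a simply transitive ${\rm SU}(2)$. By Proposition \ref{S3} and reversibility, $F$ is round.
\end{proof}

\section{Proofs of Theorems \ref{Main1} and \ref{Main2}}

Let $(M,F)$ be as in Theorem \ref{Main1}. If it has conjugate points, Proposition \ref{sphere} gives case (1). Otherwise its universal cover satisfies Assumption \ref{ass}. If $\sU\neq\emptyset$, Proposition \ref{Minkowski} gives case (2), the decomposition being invariant under the deck group. If $\sU=\emptyset$, then $F$ is Randers and Proposition \ref{Randers} gives case (2) or (3). This proves Theorem \ref{Main1}.

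Let $(M,F)$ be as in Theorem \ref{Main2}. If it has conjugate points, Propositions \ref{sphere} and \ref{standard} give case (1). Otherwise, Propositions \ref{Minkowski} and \ref{Randers} give $F=F_0+df$, where $F_0$ is Minkowski or hyperbolic and both terms are $G$-invariant.

If $F_0$ is Minkowski, $G$ acts by affine maps preserving a Euclidean metric. Then $|\nabla f|$ and $\Delta f$ are constant, and Bochner's formula gives $\nabla^2f=0$. So $F$ is Minkowski.

If $F_0$ is hyperbolic and $df\neq0$, then $|\nabla f|$ and the eigenvalues of $\nabla^2f$ are constant. So the level sets of $f$ are parallel hypersurfaces, all with the same constant principal curvatures. By E. Cartan's classification of isoparametric families in hyperbolic space \cite{Ca}, they are horospheres. Thus $f$ is a multiple of a Busemann function, which proves Theorem \ref{Main2}.

\end{document}
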